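\documentclass[12pt,a4paper]{article}

\usepackage{amssymb}
\usepackage{amsmath, amsthm}
\usepackage{geometry}

\def\RR{{\mathbb{R}}}
\def\ZZ{{\mathbb{Z}}}
\newcommand{\OPT}{{\rm OPT}}
\newcommand{\one}{{\bf 1}}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title{Online matching on the line\\ by random thresholding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online matching on the line, servers are placed on the real line, and each of $n$ requests must be matched on arrival to a free server. The goal is to minimize the total distance. The best known competitive ratio is $O(\log n)$, with or without randomization (Gupta and Lewi 2012, Raghvendra 2018). The best known lower bound is $\Omega(\sqrt{\log n})$ (Peserico and Scquizzato 2021).

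We show that the exponent $1/2$ is the correct one for randomized algorithms, by giving an algorithm of competitive ratio $O(\sqrt{\log n\log\log n})$ against an oblivious adversary. It draws one random number $\lambda$, charges $\lambda$ per unit of distance to the right and $1-\lambda$ per unit to the left, and always occupies the optimal set of servers for these charges. Each free server can be viewed as a parametric Hall blocker in the sense of Hayashi, Hirai, and Sakabe. The analysis follows the motion of the critical parameters as requests arrive.
\end{abstract}

\section{Introduction}
For a given multiset $S$ of {\em servers} in $\RR$, the {\em online matching problem on the line} asks to serve {\em requests} $r_1,\ldots,r_n\in\RR$, where $n\leq |S|$. When $r_t$ arrives, it is matched irrevocably to a free server $s_t$ at cost $|r_t-s_t|$. Let $\OPT$ be the minimum cost of an offline matching of all requests. A randomized algorithm is {\em $\rho$-competitive} if its expected cost is at most $\rho\cdot\OPT$ on every input fixed in advance.

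The problem was introduced, for general metric spaces, by Kalyanasundaram and Pruhs~\cite{KP} and by Khuller, Mitchell, and Vazirani~\cite{KMV}. Their {\em permutation algorithm} keeps the set of used servers equal to that of an optimal matching of the requests seen so far, and has ratio $2n-1$. With randomization, the ratio for general metrics is $O(\log^2 n)$~\cite{BBGN}, and is $\Omega(\log n)$ already for a uniform metric~\cite{MNP}.

For the line, Gupta and Lewi~\cite{GL} gave randomized $O(\log n)$-competitive algorithms, and Raghvendra~\cite{R} proved the same bound for a deterministic algorithm. Antoniadis, Fischer, and T\"onnis~\cite{AFT} showed that $\Omega(\log n)$ is unavoidable under certain locality and symmetry conditions on the algorithm. For unrestricted algorithms, only constant lower bounds were known until Peserico and Scquizzato~\cite{PS} proved $\Omega(\sqrt{\log n})$, even for randomized ones. To our knowledge, no upper bound $o(\log n)$ has been obtained; see \cite{BSS} for a recent account. Constant ratios are possible if matched requests may be reassigned~\cite{GKS,MN}, which we do not allow.

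In this paper, we close the gap for randomized algorithms up to a factor $\sqrt{\log\log n}$. The main result (Theorem~\ref{thm:main}) is an algorithm of competitive ratio
\[
O\bigl(\sqrt{\log n\,\log\log n}\bigr).
\]
Thus the randomized competitive ratio of the line is $(\log n)^{1/2+o(1)}$. The algorithm is the permutation algorithm for an asymmetric distance, in which rightward and leftward movements have weights $\lambda$ and $1-\lambda$ for a random $\lambda\in[1/4,3/4]$. In this sense it follows a perturbed leader~\cite{KV}, with a one-dimensional perturbation. It does not need to know $n$.

A similar structure appears in the work of Hayashi, Hirai, and Sakabe~\cite{HHS} on matrix scaling. For a bipartite graph without a perfect matching, they study the whole family of {\em parametric Hall blockers}, the maximizers of $(1-\lambda)|X|-\lambda|\Gamma(X)|$. They show that the limit of the Sinkhorn algorithm records the critical values of $\lambda$, so that every member of the family is obtained by thresholding one vector. On the line, the position of each free server is given by such a family, in a graph that changes in time. Our algorithm thresholds all these families at a common random value, and pays only when a critical parameter moves across this value. The families are explicit here, so the Sinkhorn iteration itself need not be run.

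The analysis is based on the increment $\pi_t(\lambda)$ of the optimal value caused by $r_t$. Its derivative in $\lambda$ is the displacement $s_t-r_t$. Hence the expected cost of $r_t$ is proportional to the total variation of $\pi_t$, whereas $\sum_t\pi_t(\lambda)\leq\OPT$. The task is therefore to limit oscillations of $\pi_t$ at small heights. For this we attach a price to each critical parameter, and show that the price rises whenever the parameter moves, in either direction (Proposition~\ref{prop:crossing}).

We do not know whether the factor $\sqrt{\log\log n}$ can be removed. The deterministic ratio also remains open between $\Omega(\sqrt{\log n})$ and $O(\log n)$.

\paragraph{Organization.}
Section~\ref{sec:line} describes the optimal sets of servers for asymmetric distances. Section~\ref{sec:price} studies their dependence on time and on the parameter. Section~\ref{sec:algorithm} states the algorithm and bounds its competitive ratio.

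\paragraph{Notation.}
We write $[k]:=\{1,\ldots,k\}$, $x_+:=\max(x,0)$, and $x_-:=(-x)_+$. Logarithms are to base $2$. The indicator of a statement $P$ is $\one[P]$. For a subset $E$ of the line or of the parameter interval, $|E|$ is its Lebesgue measure. We put $\Lambda:=[1/4,3/4]$, and let $m$ be the number of servers. The input is fixed throughout. A point of $\RR$ is {\em generic} if it is the position of neither a server nor a request.

\section{Matching on the line}\label{sec:line}
This section collects the offline facts that we need. Their ingredients are classical: the decomposition into levels comes from isotonic regression~\cite{BBBB}, and the nestedness of optimal server sets underlies the permutation algorithm~\cite{KP,KMV}. We give proofs, since the explicit formulas are used later.

\subsection{Matching as flow minimization}
For $t=0,1,\ldots,n$, define
\[
H_t(x):=\#\{s\in S\mid s\leq x\}-\#\{j\in[t]\mid r_j\leq x\}.
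\]
This step function equals $0$ near $-\infty$ and $m-t$ near $+\infty$. Consider a matching of $r_1,\ldots,r_t$ with free servers $u_1\leq\cdots\leq u_{m-t}$, and let $G(x):=\#\{z\mid u_z\leq x\}$. Its {\em flow} is $F:=G-H_t$. For generic $x$, the value $F(x)$ is the number of requests sent across $x$ to the right minus the number sent across $x$ to the left. For $\lambda\in(0,1)$, let
\[
C_\lambda(F):=\int_{\RR}\bigl(\lambda F(x)_++(1-\lambda)F(x)_-\bigr)\,dx.
\]
This is at most the cost of the matching.

The integrand equals $\sum_{z\in\ZZ}\bigl(\lambda\one[H_t<z\leq G]+(1-\lambda)\one[G<z\leq H_t]\bigr)$. The terms with $z\notin[m-t]$ do not depend on $G$, and their total integral is an affine function $\ell_t(\lambda)$. Therefore
\begin{equation}\label{eqn:levels}
C_\lambda(F)=\ell_t(\lambda)+\sum_{z\in[m-t]}f_{t,z}(u_z),
\end{equation}
where
\[
f_{t,z}(u):=\lambda\,|\{x\geq u\mid H_t(x)<z\}|+(1-\lambda)\,|\{x<u\mid H_t(x)\geq z\}|.
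\]
We suppress $\lambda$ from the notation when no confusion arises.

\subsection{Free servers as parametric minimizers}
The function $f_{t,z}$ is continuous and piecewise linear, with slope
\begin{equation}\label{eqn:slope}
\frac{d}{du}f_{t,z}(u)=\one[H_t(u)\geq z]-\lambda.
\end{equation}
It tends to $+\infty$ in both directions. Its minimizers are among the finitely many points where $H_t$ jumps from a value below $z$ to a value at least $z$; these are positions of servers. Two such points have equal values for at most one $\lambda$.

Call $\lambda$ {\em critical} if some $f_{t,z}$ has more than one minimizer, and {\em regular} otherwise. There are finitely many critical parameters. For regular $\lambda$, let $u_{t,z}$ be the minimizer of $f_{t,z}$, which is locally constant in $\lambda$. Since $f_{t,z}-f_{t,z+1}$ is nondecreasing, we have $u_{t,z}\leq u_{t,z+1}$. Let
\[
U_t:=\{u_{t,z}\mid z\in[m-t]\},\quad G_t(x):=\#\{z\mid u_{t,z}\leq x\},\quad F_t:=G_t-H_t,
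\]
where $U_t$ is a multiset. Note that $U_0=S$ and $F_0=0$.

\begin{Lem}\label{lem:nested}
Let $\lambda$ be regular, $t\in[n]$, and $\zeta:=G_t(r_t)+1$. Then $U_t$ is obtained from $U_{t-1}$ by deleting $s_t:=u_{t-1,\zeta}$. In particular,
\begin{equation}\label{eqn:step}
F_t(x)-F_{t-1}(x)=\one[x\geq r_t]-\one[x\geq s_t].
\end{equation}
Moreover, $G_{t-1}=\zeta-1$ on $(r_t,s_t)$ if $r_t<s_t$, and $G_{t-1}=\zeta$ on $(s_t,r_t)$ if $s_t<r_t$.
\end{Lem}
\begin{proof}
We have $H_t(x)=H_{t-1}(x)-\one[x\geq r_t]$. By (\ref{eqn:slope}), the function $f_{t-1,z}-f_{t,z}$ is constant on $(-\infty,r_t]$ and nondecreasing afterwards. If $z<\zeta$, then $u_{t,z}\leq r_t$ minimizes both this function and $f_{t,z}$. Hence $u_{t,z}=u_{t-1,z}$.

Likewise, $f_{t-1,z+1}-f_{t,z}$ is nonincreasing up to $r_t$ and constant afterwards. If $z\geq\zeta$, then $u_{t,z}>r_t$, and hence $u_{t,z}=u_{t-1,z+1}$. This proves the first claim. It also shows that $u_{t-1,z}\leq r_t$ for $z<\zeta$ and $u_{t-1,z}>r_t$ for $z>\zeta$, which gives the last one.
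\end{proof}

For all $\lambda\in(0,1)$, define
\[
V_t(\lambda):=\ell_t(\lambda)+\sum_{z\in[m-t]}\min_u f_{t,z}(u),\qquad \pi_t(\lambda):=V_t(\lambda)-V_{t-1}(\lambda).
\]
These functions are continuous, and affine between consecutive critical parameters. For regular $\lambda$, we have $V_t(\lambda)=C_\lambda(F_t)$.

\begin{Lem}\label{lem:increment}
\begin{itemize}
\item[(1)] For regular $\lambda$, we have $\pi_t'(\lambda)=s_t-r_t$.
\item[(2)] For regular $\lambda$ and $\zeta$ as in Lemma~\ref{lem:nested}, we have $\pi_t(\lambda)=f_{t-1,\zeta}(r_t)-\min f_{t-1,\zeta}$.
\item[(3)] For all $\lambda\in(0,1)$, we have $\pi_t(\lambda)\geq0$ and $\sum_{t\in[n]}\pi_t(\lambda)\leq\OPT$.
\end{itemize}
\end{Lem}
\begin{proof}
(1). Since $F_t$ is locally constant in $\lambda$, we have $V_t'(\lambda)=\int F_t\,dx$. Now use (\ref{eqn:step}).

(2). Suppose $r_t<s_t$. On $(r_t,s_t)$, the flow $F_{t-1}=\zeta-1-H_{t-1}$ increases by one. The integrand of $C_\lambda$ then changes by $\lambda-\one[F_{t-1}<0]=\lambda-\one[H_{t-1}\geq\zeta]$. Suppose $s_t<r_t$. On $(s_t,r_t)$, the flow $F_{t-1}=\zeta-H_{t-1}$ decreases by one, and the integrand changes by $\one[H_{t-1}\geq\zeta]-\lambda$. By (\ref{eqn:slope}), the total change is $f_{t-1,\zeta}(r_t)-f_{t-1,\zeta}(s_t)$ in both cases, and trivially also when $s_t=r_t$.

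(3). Nonnegativity follows from (2) and continuity. The sum is $V_n(\lambda)$, which is at most $\OPT$ by (\ref{eqn:levels}) applied to an optimal matching.
\end{proof}

\paragraph{Relation to Hall blockers and the Sinkhorn limit.}
Fix $t$ and $z$, and consider the bounded segments between consecutive positions of servers and requests. Call a segment a {\em row} if $H_t<z$ on it, and a {\em column} otherwise. Join a row to every column lying to its left, and weight each segment by its length. Every maximal stable set of this bipartite graph consists of the rows $X$ to the left of some point $u$ and the columns $Y$ to the right of $u$. Up to a term independent of $u$, the value $-f_{t,z}(u)$ is $\lambda$ times the weight of $X$ plus $1-\lambda$ times the weight of $Y$.

Thus, minimizing $f_{t,z}$ is the parametric stable set problem of \cite[Section 3]{HHS}, with $\lambda$ and $1-\lambda$ exchanged. As $\lambda$ grows, $u_{t,z}$ runs through the chain of extreme stable sets. The intervals between its consecutive positions form the principal partition, which gives the diagonal blocks of the Sinkhorn limit once isolated vertices are deleted. The free server jumps over a block of row weight $R$ and column weight $C$ at $\lambda=C/(R+C)$.

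\section{Parametric analysis of the flows}\label{sec:price}
We prove two estimates that hold for all times and parameters together. The first bounds the range of the flow at a point. The second bounds how often the flow can change within this range at a low price.

Define
\[
\Phi(x):=\max\{|F_t(x)|\mid 0\leq t\leq n,\ \lambda\in\Lambda\mbox{ regular}\}.
\]
Only finitely many flows occur. Hence $\Phi$ is a right-continuous step function with bounded support.

\begin{Prop}\label{prop:maximal}
$\int_\RR\Phi(x)\,dx\leq16\,\OPT$.
\end{Prop}
\begin{proof}
Fix an optimal matching of all $n$ requests, and let $K(x)$ be the number of its pairs separated by $x$. Then $\int K\,dx=\OPT$. Its restriction to the first $t$ requests has a flow $F^*=G^*-H_t$, where $G^*$ is nondecreasing, $0\leq G^*\leq m-t$, and $|F^*|\leq K$ at generic points.

Let $\theta>0$ and $E:=\{K>\theta\}$. We claim that every generic $x$ with $\Phi(x)>2\theta$ belongs to a nondegenerate closed interval $J$ with $|E\cap J|\geq|J|/4$. This is clear if $x\in E$. So let $K(x)\leq\theta$, and choose $t,\lambda$ with $|F_t(x)|>2\theta$.

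Suppose $F_t(x)>2\theta$. Then $z:=G_t(x)>G^*(x)+\theta$. In particular $z\in[m-t]$, and $u_{t,z}<x$. Let $J:=[u_{t,z},x]$. From $f_{t,z}(u_{t,z})\leq f_{t,z}(x)$ and (\ref{eqn:slope}), the set $\{H_t\geq z\}$ occupies at least a fraction $\lambda\geq1/4$ of $J$. At a point $v\in J$ of this set, $F^*(v)\leq G^*(x)-z<-\theta$. Hence $v\in E$ if $v$ is generic.

Suppose $F_t(x)<-2\theta$. Then $G_t(x)<G^*(x)-\theta$, and $z:=G_t(x)+1\in[m-t]$. Let $J:=[x,u_{t,z}]$. Now $\{H_t<z\}$ occupies at least a fraction $1-\lambda\geq1/4$ of $J$, and there $F^*(v)\geq G^*(x)-G_t(x)>\theta$. This proves the claim.

We finish by the covering argument of the Hardy--Littlewood maximal inequality. A finite family of intervals has a subfamily with the same union that covers each point at most twice. Hence the union of all intervals $J$ as above has measure at most $8|E|$. Therefore
\[
\int\Phi\,dx=2\int_0^\infty|\{\Phi>2\theta\}|\,d\theta\leq16\int_0^\infty|\{K>\theta\}|\,d\theta=16\,\OPT.\qedhere
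\]
\end{proof}

By (\ref{eqn:step}), we have $\Phi\geq1$ between $r_t$ and $s_t$. Consequently,
\begin{equation}\label{eqn:longest}
|s_t-r_t|\leq16\,\OPT\qquad(\lambda\in\Lambda\mbox{ regular}).
\end{equation}

For $0\leq t<n$, define the {\em price} of a point $x$ by
\[
p_t(x,\lambda):=\min_{z\in[m-t]}\bigl(f_{t,z}(x)-\min f_{t,z}\bigr)\geq0.
\]
To study it, fix a generic $x$ and split each minimization at $x$. For $0\leq t\leq n$ and $i\in\ZZ$, let
\begin{eqnarray*}
A_{t,i}(\lambda)&:=&\sup_{u\leq x}\int_u^x\bigl(\one[H_t(v)-H_t(x)\geq i]-\lambda\bigr)\,dv,\\
B_{t,i}(\lambda)&:=&\sup_{u\geq x}\int_x^u\bigl(\lambda-\one[H_t(v)-H_t(x)\geq i]\bigr)\,dv.
\end{eqnarray*}
These take values in $[0,\infty]$. Observe that $A_{t,i}(\lambda)$ is nonincreasing in both $i$ and $\lambda$, while $B_{t,i}(\lambda)$ is nondecreasing in both.

\begin{Lem}\label{lem:AB}
\begin{itemize}
\item[(1)] For $t<n$, we have $p_t(x,\lambda)=\min_{i}\max(A_{t,i}(\lambda),B_{t,i}(\lambda))$.
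\item[(2)] Let $\lambda$ be regular. Then $A_{t,i}>B_{t,i}$ if $F_t(x)\geq i$, and $A_{t,i}<B_{t,i}$ otherwise.
\item[(3)] If $r_t<x$, then $B_{t,i}=B_{t-1,i}$ and $A_{t-1,i}\leq A_{t,i}\leq A_{t-1,i-1}$.
\item[(4)] If $r_t>x$, then $A_{t,i}=A_{t-1,i}$ and $B_{t-1,i}\leq B_{t,i}\leq B_{t-1,i+1}$.
\end{itemize}
\end{Lem}
\begin{proof}
(1), (2). Put $z:=H_t(x)+i$, so that $F_t(x)\geq i$ means $G_t(x)\geq z$. If $z\in[m-t]$, then (\ref{eqn:slope}) gives
\[
A_{t,i}=f_{t,z}(x)-\min_{u\leq x}f_{t,z}(u),\qquad B_{t,i}=f_{t,z}(x)-\min_{u\geq x}f_{t,z}(u).
\]
Their maximum is $f_{t,z}(x)-\min f_{t,z}$. For regular $\lambda$, the unique minimizer $u_{t,z}$ differs from $x$, and lies to its left precisely when $G_t(x)\geq z$. If $z\leq0$, then $A_{t,i}=\infty$ and $B_{t,i}<\infty$. If $z>m-t$, then $B_{t,i}=\infty$ and $A_{t,i}<\infty$. Both claims follow.

(3), (4). From time $t-1$ to time $t$, the difference $H(v)-H(x)$ changes by $\one[v<r_t]$ if $r_t<x$, and by $-\one[v\geq r_t]$ if $r_t>x$.
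\end{proof}

Thus prices never decrease. A late request therefore bounds all earlier prices near it:
\begin{Cor}\label{cor:witness}
For generic $x$, regular $\lambda$, and $1\leq t\leq t^*\leq n$, we have
\[
p_{t-1}(x,\lambda)\leq\pi_{t^*}(\lambda)+|x-r_{t^*}|.
\]
\end{Cor}
\begin{proof}
By Lemma~\ref{lem:AB}, $p_{t-1}(x,\lambda)\leq p_{t^*-1}(x,\lambda)$. By (\ref{eqn:slope}), the price is $1$-Lipschitz in $x$. By Lemma~\ref{lem:increment}~(2), $p_{t^*-1}(r_{t^*},\lambda)\leq\pi_{t^*}(\lambda)$.
\end{proof}

We come to the central estimate. For generic $x$ and $h>0$, let $X_t(x,h)$ be the set of regular $\lambda\in\Lambda$ such that $x$ lies between $r_t$ and $s_t(\lambda)$, and $p_{t-1}(x,\lambda)\leq h$.

\begin{Prop}\label{prop:crossing}
For every generic $x$ and $h>0$,
\[
\sum_{t\in[n]}\int_{X_t(x,h)}|s_t(\lambda)-x|\,d\lambda\leq2h\,\Phi(x).
\]
\end{Prop}
\begin{proof}
Let $X_{t,i}$ be the set of $\lambda\in X_t(x,h)$ with $\{F_{t-1}(x),F_t(x)\}=\{i-1,i\}$. By (\ref{eqn:step}), these sets partition $X_t(x,h)$. They are empty unless $-\Phi(x)<i\leq\Phi(x)$. So it suffices to bound the contribution of each fixed $i$ by $h$.

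Let $\lambda\in X_{t,i}$, and suppose first that $r_t<x<s_t$. The flow at $x$ rises from $i-1$ to $i$. By Lemma~\ref{lem:AB}~(2) and (3),
\[
A_{t-1,i}<B_{t-1,i}=B_{t,i}<A_{t,i}\leq A_{t-1,i-1}.
\]
By Lemma~\ref{lem:AB}~(1) and monotonicity in $i$, we get $p_{t-1}(x,\lambda)=B_{t-1,i}(\lambda)$. By Lemma~\ref{lem:nested}, the corresponding level is $H_{t-1}(x)+i=G_{t-1}(x)+1=\zeta$. Hence the supremum defining $B_{t-1,i}$ is attained at $s_t$ throughout a neighborhood of $\lambda$, and $B_{t-1,i}'(\lambda)=s_t-x$.

If $s_t<x<r_t$, then in the same way
\[
B_{t-1,i}<A_{t-1,i}=A_{t,i}<B_{t,i}\leq B_{t-1,i+1},
\]
and we get $p_{t-1}(x,\lambda)=A_{t-1,i}(\lambda)$ and $A_{t-1,i}'(\lambda)=s_t-x$.

The side of $x$ on which $r_t$ lies does not depend on $\lambda$. So, on $X_{t,i}$, the price agrees with a single monotone piecewise linear function of $\lambda$ whose derivative is $s_t-x$. It follows that
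\[
\int_{X_{t,i}}|s_t-x|\,d\lambda=|Y_t|,\qquad Y_t:=\{p_{t-1}(x,\lambda)\mid\lambda\in X_{t,i}\}\subseteq[0,h].
\]
In both cases we have also shown, for $\lambda\in X_{t,i}$, that
\begin{equation}\label{eqn:minmax}
p_{t-1}(x,\lambda)=\max(A_{t-1,i}(\lambda),B_{t-1,i}(\lambda))=\min(A_{t,i}(\lambda),B_{t,i}(\lambda)).
\end{equation}

Now let $t<t'$, $\lambda\in X_{t,i}$, and $\lambda'\in X_{t',i}$. If $\lambda\leq\lambda'$, then $B_{t,i}(\lambda)\leq B_{t'-1,i}(\lambda')$. Otherwise $A_{t,i}(\lambda)\leq A_{t'-1,i}(\lambda')$. In either case, (\ref{eqn:minmax}) gives $p_{t-1}(x,\lambda)\leq p_{t'-1}(x,\lambda')$. Thus $Y_t$ and $Y_{t'}$ share at most one point, and $\sum_t|Y_t|\leq h$.
\end{proof}

\section{Serving requests by random thresholding}\label{sec:algorithm}
The algorithm is as follows.
\begin{description}
\item[Algorithm: Random Threshold]
\item[0:] Choose $\lambda$ uniformly at random from $\Lambda=[1/4,3/4]$. Let $U_0:=S$.
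\item[1:] When $r_t$ arrives, compute the minimizer $u_{t,z}$ of $f_{t,z}$ for each $z\in[m-t]$. Let $U_t$ be the multiset of these points.
\item[2:] Match $r_t$ to the server $s_t$ in $U_{t-1}\setminus U_t$, and go to step 1.
\end{description}
With probability one, $\lambda$ is regular. Then step 2 is well-defined by Lemma~\ref{lem:nested}. Step 1 uses only $S$ and $r_1,\ldots,r_t$, and takes one scan of the line for each $z$.

\begin{Thm}\label{thm:main}
For every multiset of servers on the line and every sequence of $n\geq4$ requests, the expected cost of the algorithm is $O(\sqrt{\log n\,\log\log n})\cdot\OPT$, with an absolute implied constant.
\end{Thm}

By \cite{PS}, no randomized algorithm is $(\sqrt{\log(n+1)}/15)$-competitive when $n+1$ is a power of two. Hence:
\begin{Cor}
The optimal randomized competitive ratio of online matching on the line with at most $n$ requests is $(\log n)^{1/2+o(1)}$.
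\end{Cor}

The rest of the section proves the theorem. By (\ref{eqn:longest}), we may assume $\OPT>0$. By Lemma~\ref{lem:increment}~(1), the expected cost is $2\sum_tc_t$, where
\[
c_t:=\int_\Lambda|\pi_t'(\lambda)|\,d\lambda.
\]

\subsection{Excursions of the increments}
Call $y>0$ {\em ordinary} for $t$ if it is not the value of $\pi_t$ at a critical parameter or at an end of $\Lambda$. For ordinary $y$, let $N_t(y)$ be the number of solutions of $\pi_t(\lambda)=y$ in $\Lambda$. Each solution is regular and has $\pi_t'\neq0$. Changing variables on each linear piece, we get $c_t=\int_0^\infty N_t(y)\,dy$.

An {\em excursion} of $\pi_t$ consists of an ordinary {\em height} $y$ and a connected component $(\alpha,\beta)$ of $\{\lambda\in\Lambda\mid\pi_t(\lambda)>y\}$ containing neither end of $\Lambda$. Then $\pi_t'(\alpha)>0>\pi_t'(\beta)$. That is, the request $r_t$ is sent to the right for the parameter $\alpha$, and to the left for $\beta$. Distinct excursions of the same height have disjoint closures.

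The {\em mass} of a set of excursions is the integral over $y$ of the number of its members of height $y$. The same change of variables shows:
\begin{itemize}
\item[($*$)] If every member of a set of excursions of $\pi_t$ has an end in $Z\subseteq\Lambda$, then the mass of the set is at most $\int_Z|\pi_t'|\,d\lambda$.
\end{itemize}
All sets $Z$ used below are finite unions of intervals.

The {\em flat end} of an excursion is the one of $\alpha,\beta$ with smaller $|\pi_t'|$, say $\alpha$ in a tie. Its {\em scale} is the number $L\in\{2^j\mid j\in\ZZ\}$ such that $L\leq|\pi_t'|<2L$ at the flat end. Let $\mu_t(L)$ be the mass of the excursions of $\pi_t$ of scale $L$. Put
\[
{\cal L}:=\{2^j\mid j\in\ZZ,\ \OPT/n\leq2^j\leq16\,\OPT\}.
\]
This set has at most $k:=\log n+5$ elements.

\begin{Lem}\label{lem:reduction}
$\displaystyle\sum_tc_t\leq4\,\OPT+2\sum_{L\in{\cal L}}\sum_t\mu_t(L)$.
\end{Lem}
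\begin{proof}
The number $N_t(y)$ is at most twice the number of excursions of height $y$, plus $\one[y<\pi_t(1/4)]+\one[y<\pi_t(3/4)]$. After integration over $y$ and summation over $t$, the indicators contribute at most $2\,\OPT$, by Lemma~\ref{lem:increment}~(3). By (\ref{eqn:longest}), no scale exceeds $16\,\OPT$. By ($*$) applied to flat ends, the excursions of $\pi_t$ of scale less than $\OPT/n$ have mass at most $|\Lambda|\cdot2\,\OPT/n=\OPT/n$.
\end{proof}

\subsection{A bound for one scale}
Let $a\leq1/4$ be a power of two, to be chosen later, and let $b:=1+\log(1/a)$. For $L\in{\cal L}$, define
\[
Z_t(L):=\{\lambda\in\Lambda\mid\pi_t(\lambda)>aL\},\qquad c_t(L):=\int_{8aL}^{16aL}N_t(y)\,dy.
\]
Partition the line into half-open intervals of length $L/4$, called {\em $L$-cells}. For an open interval $D$, let $\Phi_D:=\min_{x\in D}\Phi(x)$. Since $\Phi$ is a right-continuous step function, this minimum is attained at a generic point.

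\begin{Lem}\label{lem:scale}
For each $L\in{\cal L}$, there is a finite family ${\cal D}(L)$ of open intervals of length $2aL$, possibly with repetitions, such that at most $b$ members are centered in any one $L$-cell, and
\[
\sum_t\mu_t(L)\leq\sum_t\left(6L\,|Z_t(L)|+\frac{c_t(L)}{4}\right)+34\sum_{D\in{\cal D}(L)}|D|\,\Phi_D.
\]
\end{Lem}
\begin{proof}
We put the requests into groups, and use the last request of each group to bound the prices met by the others.

For each $t$, choose an ordinary $h_t\in[8aL,16aL]$ with $N_t(h_t)\leq c_t(L)/(8aL)$. Define
\[
W_t:=\{\lambda\in\Lambda\mid\pi_t(\lambda)>h_t\},\qquad w_t:=2L\,|W_t|+aL\,N_t(h_t).
\]
Since $W_t\subseteq Z_t(L)$, we have
\begin{equation}\label{eqn:w}
w_t\leq2L\,|Z_t(L)|+c_t(L)/8.
\end{equation}
By ($*$) applied to flat ends, $\mu_t(L)\leq2L|\Lambda|=L$. So $\mu_t(L)\leq w_t$ whenever $w_t\geq L$, and we set these requests aside.

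Suppose $w_t<L$. If $N_t(h_t)=0$, then $W_t$ is empty or equals $\Lambda$. The latter would give $w_t=L$, so $w_t=0$. If $N_t(h_t)\geq1$, then $w_t\geq aL$. Thus $w_t$ lies in one of the $b$ sets
\[
\{0\},\quad[aL,2aL),\quad[2aL,4aL),\quad\ldots,\quad[L/2,L).
\]
Group the remaining indices $t$ according to this set and to the $L$-cell containing $r_t$.

Fix a nonempty group, and let $t^*$ be its largest index. Put $D:=(r_{t^*}-aL,r_{t^*}+aL)$ into ${\cal D}(L)$, and choose a generic $x\in D$ with $\Phi(x)=\Phi_D$. Every $t$ in the group satisfies $w_{t^*}\leq2w_t$ and $0<|x-r_t|\leq L/2$. We divide the excursions of $\pi_t$ of scale $L$ into four kinds.

(i) The height exceeds $aL$. Then the flat end is in $Z_t(L)$. By ($*$), the mass is at most $2L|Z_t(L)|$.

(ii) The height is at most $aL$, and the flat end is in $W_{t^*}$. By ($*$), the mass is at most $2L|W_{t^*}|$.

(iii) The height is at most $aL$, and only the other end is in $W_{t^*}$. Then $[\alpha,\beta]$ contains a solution of $\pi_{t^*}(\lambda)=h_{t^*}$. So there are at most $N_{t^*}(h_{t^*})$ such excursions of each height, and the mass is at most $aL\,N_{t^*}(h_{t^*})$.

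(iv) The height is at most $aL$, and neither end is in $W_{t^*}$. Let $\lambda:=\alpha$ if $x>r_t$, and $\lambda:=\beta$ if $x<r_t$. For this parameter, $r_t$ is sent in the direction of $x$ over a distance at least $L$. Hence $x$ lies between $r_t$ and $s_t$, and $|\pi_t'(\lambda)|=|s_t-r_t|\leq2|s_t-x|$. By Corollary~\ref{cor:witness},
\[
p_{t-1}(x,\lambda)\leq h_{t^*}+aL\leq17aL.
\]
So $\lambda\in X_t(x,17aL)$. By ($*$), the mass is at most $2\int_{X_t(x,17aL)}|s_t-x|\,d\lambda$.

Kinds (ii) and (iii) together have mass at most $w_{t^*}\leq2w_t$. By Proposition~\ref{prop:crossing}, the masses of kind (iv), summed over the whole group, are at most $68aL\,\Phi(x)=34|D|\Phi_D$. Adding over all groups and the requests set aside, we obtain
\[
\sum_t\mu_t(L)\leq\sum_t\bigl(2L|Z_t(L)|+2w_t\bigr)+34\sum_{D\in{\cal D}(L)}|D|\Phi_D.
\]
The lemma now follows from (\ref{eqn:w}).
\end{proof}

\subsection{Summation over the scales}
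The intervals of ${\cal D}(L)$ may be placed where $\Phi$ is large, and those of different scales may overlap. Taking the minimum of $\Phi$ over each interval controls both effects.

\begin{Lem}\label{lem:packing}
$\displaystyle\sum_{L\in{\cal L}}\sum_{D\in{\cal D}(L)}|D|\,\Phi_D\leq64\,b\,(2ak+1)\,\OPT$.
\end{Lem}
\begin{proof}
The left-hand side equals $\int_0^\infty\sigma(\theta)\,d\theta$, where $\sigma(\theta)$ is the sum of $|D|$ over all members $D$ contained in $\{\Phi>\theta\}$. Each such $D$ lies in one connected component $Q$ of this set. Then its scale satisfies $2aL\leq|Q|$, and its center lies in one of the at most $4|Q|/L+2$ cells meeting $Q$. So the contribution of $Q$ is at most
\[
\sum_{L\in{\cal L}:\,2aL\leq|Q|}b\cdot2aL\left(\frac{4|Q|}{L}+2\right)\leq b\,(8ak+4)\,|Q|,
\]
where the second terms form a geometric series. Hence $\sigma(\theta)\leq4b(2ak+1)\,|\{\Phi>\theta\}|$. Integrate over $\theta$, and apply Proposition~\ref{prop:maximal}.
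\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $\lambda$, the sum of the powers of two $L$ with $aL<\pi_t(\lambda)$ is at most $2\pi_t(\lambda)/a$. By Lemma~\ref{lem:increment}~(3),
\[
\sum_t\sum_{L\in{\cal L}}L\,|Z_t(L)|\leq\frac2a\int_\Lambda\sum_t\pi_t(\lambda)\,d\lambda\leq\frac{\OPT}{a}.
\]
The intervals $(8aL,16aL)$ are disjoint, so $\sum_Lc_t(L)\leq c_t$. Combining Lemmas~\ref{lem:reduction}, \ref{lem:scale}, and \ref{lem:packing}, we get
\[
\sum_tc_t\leq4\,\OPT+\frac{12}{a}\,\OPT+\frac12\sum_tc_t+4352\,b\,(2ak+1)\,\OPT.
\]
The sum $\sum_tc_t$ is finite, so the third term can be moved to the left. The expected cost is therefore
\[
2\sum_tc_t=O\left(\frac1a+(a\log n+1)\log\frac1a\right)\cdot\OPT.
\]
Let $a$ be the largest power of two not exceeding $1/(4\sqrt{\log n\,\log\log n})$. Then $\log(1/a)=O(\log\log n)$, and the theorem follows.
\end{proof}

\begin{Rem}
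The factor $\sqrt{\log\log n}$ comes only from the $b$ groups per cell in Lemma~\ref{lem:scale}. With a bounded number of groups, the same calculation would give $O(\sqrt{\log n})$.
\end{Rem}

\end{document}
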